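\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}
\theoremstyle{definition}
\newtheorem{defi}[thm]{DEFINITION}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\T}{\mathcal T}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\dd}{\,{\rm d}}

\begin{document}

\title{Sharp constants for endpoint multilinear Kakeya inequalities,\\
by lifting to twice the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the best constant in a geometric form of the endpoint multilinear Kakeya inequality, for planes of all dimensions, and show that densities on the space of hyperplanes give rise to extremizers. Two consequences follow for tubes in $\R^n$. The first is the sharp Euclidean counterpart of the joints theorem. The second is that Guth's inequality, in its affine invariant form, holds with the constant $(n!)^{1/(n-1)}$, which is within a factor $e$ of the best one in every dimension. The proof adds $n$ variables, solves a complex Monge--Amp\`ere equation in $\R^{2n}$, and integrates the new variables out.
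\end{abstract}

\section{Introduction}

Let $n\geq 2$. By a {\em tube} $T$ in $\R^n$ we mean a unit vector $\omega_T$ together with a Borel function $g_T:\R^n\to[0,\infty)$ that is constant along the lines parallel to $\omega_T$. The {\em mass} of a finite family $\T$ of tubes is
$$\|\T\|:=\sum_{T\in\T}\int_{\omega_T^\perp}g_T(b)\dd b\ .$$
The endpoint multilinear Kakeya inequality says that any $n$ such families satisfy
\begin{equation}\label{guth}
\int_{\R^n}\Big(\sum_{T_1\in\T_1}\cdots\sum_{T_n\in\T_n}|\omega_{T_1}\wedge\dots\wedge\omega_{T_n}|\prod_{j=1}^n g_{T_j}(x)\Big)^{\frac1{n-1}}\dd x
\leq C_n\prod_{j=1}^n\|\T_j\|^{\frac1{n-1}}\ .
\end{equation}
We write $C_n$ for the best constant. (One usually takes $g_T$ to be a multiple of the indicator function of a round cylinder of radius one. By dilation invariance, approximation in $L^1(\omega_T^\perp)$ and Fatou's lemma, this leads to the same $C_n$.)

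For transversal families the inequality was conjectured by Bennett, Carbery and Tao \cite{BCT}, who proved it away from the endpoint exponent. The endpoint is due to Guth \cite{G}, and the affine invariant form (\ref{guth}) to Bourgain and Guth \cite{BG}; see also Carbery and Valdimarsson \cite{CV}. Zhang \cite{Z} and Zorin-Kranich \cite{ZK} extended it to planes of higher dimension and to Brascamp--Lieb exponents. These endpoint proofs use algebraic topology to produce a polynomial, and they leave the constant unspecified.

Much more is known about the discrete model. A {\em joint} of a set of $L$ lines in $\R^n$ is a point on $n$ of them with independent directions. Guth and Katz \cite{GK} showed that there are $O(L^{3/2})$ joints when $n=3$. Guth conjectured that the most joints are formed by the lines of a generic arrangement of hyperplanes. Yu and Zhao \cite{YZ} confirmed this asymptotically, by proving the bound $\gamma_nL^{n/(n-1)}$ with the optimal constant
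\begin{equation}\label{gamma}
\gamma_n:=\Big(\frac{n!}{n^n}\Big)^{\frac1{n-1}}\ .
\end{equation}
Explicit constants for joints of planes and varieties are in \cite{TYZ}. These proofs count vanishing conditions at points, and they do not apply to tubes. As far as we know, even the order of growth of $C_n$ has not been determined. We therefore ask:

\medskip
\noindent{$\bullet$} {\it What are the best constants in the endpoint Kakeya inequalities, and are arrangements of hyperplanes extremal for tubes, as they are for lines?}
\medskip

We begin with the answer for (\ref{guth}).

\begin{thm}\label{thm:guth}
For every $n\geq2$,
$$\gamma_n\,(n!)^{\frac1{n-1}}\leq C_n\leq (n!)^{\frac1{n-1}}\ .$$
The two bounds differ by a factor of at most $e$, and in particular $n/e^2\leq C_n\leq n$.
\end{thm}

For the Euclidean form of the joints problem the answer is exact. Given a family $\T$, put
$$J(x):=\max_{T_1,\dots,T_n\in\T}\Big(|\omega_{T_1}\wedge\dots\wedge\omega_{T_n}|\prod_{j=1}^ng_{T_j}(x)\Big)^{\frac1{n-1}}\ .$$
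There is also a larger quantity that takes all the tubes through $x$ into account. If their directions span $\R^n$, Minkowski's existence theorem gives a polytope $Y(x)$ with surface area measure $\sum_Tg_T(x)(\delta_{\omega_T}+\delta_{-\omega_T})$. Otherwise we set $Y(x)=\{0\}$. Here and below, $|\cdot|$ applied to a set is Lebesgue measure of the appropriate dimension.

\begin{thm}[Joints of tubes]\label{thm:joints}
For every finite family $\T$ of tubes in $\R^n$,
$$\int_{\R^n}J(x)\dd x\leq\int_{\R^n}|Y(x)|\dd x\leq\gamma_n\|\T\|^{\frac n{n-1}}\ .$$
The constant $\gamma_n$ is optimal for each of the two integrals.
\end{thm}

Both theorems come from one sharp inequality for planes of arbitrary dimensions. Let $P_E$ denote the orthogonal projection onto a linear subspace $E$. A {\em convex body} is a compact convex set with non-empty interior.

\begin{defi}[Families of $k$-planes]
Let $1\leq k\leq n-1$. A {\em $k$-family} $g$ consists of a $\sigma$-finite measure space $(\Omega,\mu)$, a measurable map $\tau\mapsto E_\tau$ from $\Omega$ to the $k$-dimensional subspaces of $\R^n$, and a jointly measurable function $g_\tau(x)\geq0$ that is invariant under translation of $x$ by $E_\tau$. For $x\in\R^n$ and a convex body $K$, we set
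$$\|g\|:=\int_\Omega\int_{E_\tau^\perp}g_\tau(b)\dd b\dd\mu(\tau)\ ,\qquad
A_g(x,K):=\int_\Omega|P_{E_\tau}K|\,g_\tau(x)\dd\mu(\tau)\ .$$
\end{defi}

A finite family of tubes is a $1$-family, with $\mu$ the counting measure.

\begin{thm}[Sharp Kakeya inequality]\label{thm:main}
Let $1\leq k_1,\dots,k_m\leq n-1$ and $p_1,\dots,p_m>0$ satisfy $\sum_jp_jk_j=n$, and put $s:=\sum_jp_j>1$. For each $j$ let $g_j$ be a $k_j$-family with $\|g_j\|<\infty$, and define
\begin{equation}\label{W}
W(x):=\inf_K\frac1{|K|}\prod_{j=1}^mA_{g_j}(x,K)^{p_j}\ ,
\end{equation}
the infimum being over all convex bodies. Then
\begin{equation}\label{main}
\int_{\R^n}W(x)^{\frac1{s-1}}\dd x\leq\bigg(n!\prod_{j=1}^m\Big(\frac{\|g_j\|}{k_j!}\Big)^{p_j}\bigg)^{\frac1{s-1}}\ .
\end{equation}
For every choice of the $k_j$ and $p_j$ the constant is optimal. Equality holds for the families (\ref{crofton}) below, which are obtained by intersecting independent random hyperplanes.
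\end{thm}

\begin{remark}\label{rmk:planes}
Suppose that $\sum_jk_j=n$ and that all $p_j=1$. For subspaces $E_j$ of dimensions $k_j$, the linear map $x\mapsto(P_{E_1}x,\dots,P_{E_m}x)$ has Jacobian $|E_1\wedge\dots\wedge E_m|$, and it sends $K$ into $\prod_jP_{E_j}K$. Hence
\begin{equation}\label{box}
|E_1\wedge\dots\wedge E_m|\,|K|\leq\prod_{j=1}^m|P_{E_j}K|\ .
\end{equation}
Integrating against the $m$ families gives
\begin{equation}\label{wedge}
W(x)\geq\int|E_{\tau_1}\wedge\dots\wedge E_{\tau_m}|\prod_{j=1}^m g_{j,\tau_j}(x)\dd\mu_j(\tau_j)\ .
\end{equation}
Thus (\ref{main}) contains the multilinear Kakeya inequality for planes of \cite{Z}, with the constant $(n!/\prod_jk_j!)^{1/(m-1)}$. There can be a loss in (\ref{wedge}). This is why we obtain $C_n$ only up to a factor $e$; we do not find its exact value for $n\geq3$.
\end{remark}

Guth's method is to attach a convex body to each point of space, with large volume, but with small total width along every line. He builds these bodies from the zero set of a polynomial. We keep this scheme, and prove the optimal form of the statement that it requires.

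\begin{thm}[Fields of convex bodies]\label{thm:field}
Let $B\subset\R^n$ be a closed ball, and let $\rho\geq0$ be continuous on $B$, with $\int_B\rho<1$. Then there are convex bodies $Z(x)$, depending continuously on $x\in B$, such that
\begin{equation}\label{vol}
|Z(x)|\geq\frac{\rho(x)}{n!}\qquad\text{for all }x\in B\ ,
\end{equation}
and such that, for all $1\leq k\leq n-1$, all $k$-dimensional subspaces $E$ and all $b\in\R^n$,
\begin{equation}\label{proj}
\int_{B\cap(b+E)}|P_EZ(x)|\dd x\leq\frac1{k!}\ .
\end{equation}
\end{thm}

Our strategy for Theorem \ref{thm:field} resembles one used by Carlen and Figalli \cite{CF}. They needed stability for a Gagliardo--Nirenberg inequality in $\R^2$, to which the available method did not apply. Following Bakry (see \cite{BGL}), they passed to $\R^2\times\R^2$, where that method does apply to the Sobolev inequality. They prescribed the dependence on the two new variables, and then integrated these variables out. No constant is lost in such a passage from one dimension to another.

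Our situation is similar. The natural tool in $\R^n$ is the real Monge--Amp\`ere equation, which underlies Serre's inequality for divergence-free tensors \cite{Se}. Applied to $\sum_Tg_T\,\omega_T\otimes\omega_T$, that inequality gives (\ref{guth}) only with the {\em square} of the wedge product, a weaker statement that is not affine invariant. (See also \cite{DP} for Kakeya-type bounds for vector fields.) In $\R^n\times\R^n=\C^n$, however, Yau's theorem \cite{Y} provides a plurisubharmonic function $U(x+iy)$ with prescribed Monge--Amp\`ere density, and its mass on every complex plane is known exactly. We prescribe the density to be $\rho(x)/n!$ times a narrow bump in $y$. After an averaging in $x$, the function $U$ is almost convex in $y$, and $Z(x)$ will be the convex hull of its slopes across the bump. Integrating out $y$ gives both (\ref{vol}) and (\ref{proj}).

Two further ideas have a history. Solving Yau's equation with a concentrating right hand side is Demailly's technique \cite{De}. That a complex Monge--Amp\`ere measure carried by $\R^n$ is described by convex bodies of normal derivatives goes back to Bedford and Taylor \cite{BT}. We use neither of their results. Apart from Yau's theorem, our proofs of Theorems \ref{thm:guth}--\ref{thm:field} need only classical facts on subharmonic functions and convex bodies.

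Theorem \ref{thm:field} is proved in Section \ref{sect:field}, and the Kakeya inequalities are derived from it in Section \ref{sect:kakeya}.

\section{Existence results for fields of convex bodies}\label{sect:field}

Throughout this section $B$ and $\rho$ are as in Theorem \ref{thm:field}. We may assume that $B=\{|x|\leq R\}$.

\subsection{From $\R^n$ to $\C^n$}

Write $z=x+iy$. For a smooth real function $U$ on $\C^n$, let $\HH[U]$ be the Hermitian matrix
\begin{equation}\label{H}
\HH[U]_{jl}:=4\frac{\partial^2U}{\partial z_j\partial\bar z_l}=U_{x_jx_l}+U_{y_jy_l}+i\,(U_{x_jy_l}-U_{y_jx_l})\ .
\end{equation}
Then $(2i\partial\bar\partial U)^n=n!\det\HH[U]\dd x\dd y$. For a matrix $M$ and a subspace $E\subset\R^n$ with orthonormal basis $e_1,\dots,e_k$, let $M_E$ be the $k\times k$ matrix with entries $e_\alpha^TMe_\beta$.

The Fubini--Study potential
$$U_0(z):=\frac1{4\pi}\log(1+|z|^2)$$
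satisfies $\det\HH[U_0]=\pi^{-n}(1+|z|^2)^{-n-1}$, and this function has integral $1/n!$ over $\C^n$.

\begin{defi}[Admissible potentials]
We denote by $\LL$ the set of real functions $U$ on $\C^n$ such that $U-U_0$ extends smoothly to $\CP^n$ and $\HH[U]>0$ on $\C^n$.
\end{defi}

We use Yau's theorem \cite{Y} in the following form. {\it If $(X,\omega)$ is a compact K\"ahler manifold of dimension $n$, and $\nu$ is a smooth positive volume form with $\int_X\nu=\int_X\omega^n$, then there is a smooth real function $\varphi$ such that $\omega+2i\partial\bar\partial\varphi>0$ and $(\omega+2i\partial\bar\partial\varphi)^n=\nu$.}

\begin{prop}\label{prop:lift}
{\rm (i)} If $F\in C_c^\infty(\C^n)$ is non-negative and $\int F<1$, there is $U\in\LL$ with $\det\HH[U]\geq F/n!$.

{\rm (ii)} If $U\in\LL$, $E\subset\R^n$ is a $k$-dimensional subspace and $b\in\R^n$, then
\begin{equation}\label{mass}
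\int_{b+E}\int_E\det\big(\HH[U]_E\big)(x+iy)\dd y\dd x=\frac1{k!}\ .
\end{equation}

{\rm (iii)} If $U\in\LL$ and $\chi\in C_c^\infty(\R^n)$ is a probability density, then the function
$$(U*\chi)(z):=\int_{\R^n}U(z-\xi)\chi(\xi)\dd\xi$$
belongs to $\LL$.
\end{prop}

\begin{proof}
For (i), apply Yau's theorem on $\CP^n$ with $\omega=2i\partial\bar\partial U_0$ and
$$\nu=F\dd x\dd y+\Big(1-\int F\Big)\omega^n\ ,$$
and take $U=U_0+\varphi$. Both $\nu$ and $\omega^n$ have total mass one.

For (ii), note that $L=b+E+iE$ is a complex affine plane, whose closure in $\CP^n$ is a copy of $\CP^k$. The left side of (\ref{mass}) is $\frac1{k!}\int_L(2i\partial\bar\partial U)^k$. By Stokes' theorem on the closure of $L$, it does not change if $U$ is replaced by $U_0$. In suitable orthonormal coordinates $w$ on $L$, we have $U_0=\frac1{4\pi}\log(c^2+|w|^2)$ for some $c\geq1$. After scaling $w$ by $c$, the integral is the one computed above, in dimension $k$.

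For (iii), recall that translations extend to automorphisms of $\CP^n$. In homogeneous coordinates $[z_0:z]$,
$$U_0(\,\cdot-\xi)-U_0=\frac1{4\pi}\log\frac{|z_0|^2+|z-z_0\xi|^2}{|z_0|^2+|z|^2}\ ,$$
which is smooth on $\CP^n\times\R^n$. So $U*\chi-U_0$ extends smoothly, and $\HH[U*\chi]=\HH[U]*\chi>0$.
\end{proof}

\subsection{Controlling the potential near $\R^n$}

We shall apply Proposition \ref{prop:lift} to functions $F$ that concentrate on $\R^n$, so we need estimates that hold uniformly over $\LL$. Put $a:=(3i,\dots,3i)$, and call $U\in\LL$ {\em normalized} if $\max_{|z-a|\leq1}U(z)=0$. This can always be arranged by adding a constant.

\begin{lm}\label{lm:slice}
For every $R'>0$ there is a constant $C$, depending only on $n$ and $R'$, such that every normalized $U\in\LL$ satisfies
$$\int_{|x|\leq R'}|U(x+iy)|\dd x\leq C\qquad\text{for all }|y|\leq1\ .$$
\end{lm}

\begin{proof}
Let $e\in\C^n$ be a unit vector. The function $\zeta\mapsto U(a+\zeta e)-\frac1{2\pi}\log|\zeta|$ is subharmonic and bounded above on $\{|\zeta|>1\}$, and non-positive on the unit circle. It is therefore non-positive, and so
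\begin{equation}\label{upper}
U(z)\leq\frac1{2\pi}\log_+|z-a|\qquad\text{on }\C^n\ .
\end{equation}

Choose $z^*=x^*+iy^*$ with $|z^*-a|\leq1$ and $U(z^*)=0$. Then $|x_j^*|\leq1$ and $t_j:=y_j^*-y_j\in[1,5]$ for every $j$. Now $U$ is subharmonic in each variable, and $|U(z)|=O(\log(2+|z|))$. By the Phragm\'en--Lindel\"of principle, in each half-plane $\{{\rm Im}\,z_j>y_j\}$ it lies below the Poisson integral of its boundary values. Using this for $j=1,\dots,n$ in turn, we get
$$0=U(z^*)\leq\int_{\R^n}U(x+iy)\Pi(x)\dd x\ ,\qquad
\Pi(x):=\prod_{j=1}^n\frac{t_j}{\pi\big(t_j^2+(x_j-x_j^*)^2\big)}\ .$$
Hence $\int|U|\,\Pi\leq2\int U_+\Pi$. The kernel $\Pi$ is comparable to $\prod_j(1+x_j^2)^{-1}$, with constants depending only on $n$. The last integral is thus bounded in terms of $n$ by (\ref{upper}), and the lemma follows.
\end{proof}

The next lemma shows that, after averaging in $x$, only the $y$-derivatives matter in (\ref{H}).

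\begin{lm}\label{lm:average}
Let $\chi\in C_c^\infty(\R^n)$ be a probability density supported in the unit ball. There is $\Lambda\geq1$, depending only on $n$, $R$ and $\chi$, such that for every normalized $U\in\LL$ the function $\bar U:=U*\chi*\chi$ satisfies
\begin{equation}\label{Lambda}
|\nabla_y\bar U|\leq\Lambda\ ,\qquad-\Lambda I\leq\HH[\bar U]-D_y^2\bar U\leq\Lambda I\qquad\text{for }x\in B,\ |y|\leq\tfrac12\ .
\end{equation}
\end{lm}

\begin{proof}
Let $V:=U*\chi$, and let $C$ denote constants depending only on $n$, $R$ and $\chi$. Putting the $x$-derivatives on $\chi$ and using Lemma \ref{lm:slice}, we find
$$|V|+|D_x^2V|\leq C\qquad\text{for }|x|\leq R+1,\ |y|\leq1\ .$$
The real part of $\HH[V]$ is $D_x^2V+D_y^2V$, and it is positive definite. Therefore $D_y^2V\geq-CI$ in the same region. So $y\mapsto V(x+iy)+C|y|^2$ is convex and bounded by a constant on the unit ball, which gives
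$$|\nabla_yV|\leq C\qquad\text{for }|x|\leq R+1,\ |y|\leq\tfrac12\ .$$
Since $\bar U=V*\chi$, the three quantities
$$\nabla_y\bar U=\nabla_yV*\chi\ ,\qquad\partial_{x_j}\nabla_y\bar U=\nabla_yV*\partial_j\chi\ ,\qquad D_x^2\bar U=D_x^2V*\chi$$
are bounded by $C$ for $x\in B$ and $|y|\leq1/2$. In view of (\ref{H}), this proves (\ref{Lambda}).
\end{proof}

\subsection{Bounding volumes and projections in terms of $\HH[\bar U]$}

We now integrate out the variable $y$. Let $\bar U\in\LL$ satisfy (\ref{Lambda}), and let $\varepsilon>0$ be so small that
$$r:=3\sqrt{\Lambda\varepsilon}\leq\tfrac12\ .$$
In particular $\varepsilon\leq1/2$. For $x\in B$, define
\begin{equation}\label{Z0}
\psi_x(y):=\bar U(x+iy)+\frac\Lambda2|y|^2\ ,\qquad Z_0(x):={\rm conv}\,\{\nabla\psi_x(y):|y|\leq\varepsilon\}\ .
\end{equation}
By (\ref{Lambda}), on $\{|y|\leq1/2\}$ we have
\begin{equation}\label{psi}
|\nabla\psi_x|\leq2\Lambda\ ,\qquad0<\HH[\bar U]\leq D^2\psi_x\leq\HH[\bar U]+2\Lambda I
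\end{equation}
in the sense of Hermitian matrices. Thus $\psi_x$ is strictly convex there, and $\nabla\psi_x$ is a diffeomorphism onto its image. It follows that $Z_0(x)$ is a convex body. It depends continuously on $x$ in the Hausdorff metric, because $\nabla\psi_x(y)$ is jointly continuous.

\begin{lm}\label{lm:bodies}
For every $x\in B$,
\begin{equation}\label{vol0}
|Z_0(x)|\geq\int_{|y|\leq\varepsilon}\det\HH[\bar U](x+iy)\dd y\ .
\end{equation}
Moreover, there is a constant $C$, depending only on $n$ and $\Lambda$, such that for every subspace $E\subset\R^n$ of dimension $1\leq k\leq n-1$,
\begin{equation}\label{proj0}
|P_EZ_0(x)|\leq\int_E\det\big(\HH[\bar U]_E\big)(x+iy)\dd y+Cr\ .
\end{equation}
\end{lm}

\begin{proof}
Fix $x$ and write $\psi=\psi_x$. A change of variables gives $|Z_0(x)|\geq\int_{|y|\leq\varepsilon}\det D^2\psi$, so (\ref{vol0}) follows from (\ref{psi}). To prove (\ref{proj0}), let $\phi$ be the restriction of $\psi(y)+|y|^2/2$ to $E$, and let $D:=\{y\in E:|y|<r\}$.

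\medskip
\noindent{\it $\bullet$ Step 1: the projection $P_EZ_0(x)$ is contained in $\nabla\phi(D)$.}
Let $\xi=\nabla\psi(y_0)$ with $|y_0|\leq\varepsilon$. By convexity and the gradient bound in (\ref{psi}), for $|y|\leq1/2$,
$$\psi(y)\geq\psi(y_0)+\xi\cdot(y-y_0)\geq\psi(0)+\xi\cdot y-4\Lambda\varepsilon\ .$$
The inequality between the outer terms is affine in $\xi$, so it holds for all $\xi\in Z_0(x)$. For such a $\xi$, and for $y\in E$ with $|y|=r$, we obtain
$$\phi(y)-\xi\cdot y\geq\phi(0)-4\Lambda\varepsilon+\tfrac92\Lambda\varepsilon>\phi(0)\ .$$
The minimum of $\phi(y)-\xi\cdot y$ over $\overline D$ is therefore attained in $D$, and at that point $\nabla\phi=P_E\xi$. Writing $S:=D^2\phi$, a positive definite $k\times k$ matrix, we conclude that
\begin{equation}\label{step1}
|P_EZ_0(x)|\leq\int_D\det S\dd y\ .
\end{equation}

\medskip
\noindent{\it $\bullet$ Step 2: comparison of the real and complex determinants.}
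Let $H:=\HH[\bar U]_E$ and let $\sigma_1,\dots,\sigma_k$ be the eigenvalues of $S$. By (\ref{psi}), $H>0$ and $H\geq S-3\Lambda I$. The min-max principle then gives
$$\det H\geq\prod_{\alpha=1}^k(\sigma_\alpha-3\Lambda)_+\geq\Big(1-3\Lambda\sum_{\alpha=1}^k\frac1{\sigma_\alpha}\Big)\det S\ .$$
Also, expanding the product, $\det(S+r^{-1}I)\geq r^{-1}\big(\sum_\alpha\sigma_\alpha^{-1}\big)\det S$. Together, these yield
\begin{equation}\label{step2}
\det S\leq\det H+3\Lambda r\,\det(S+r^{-1}I)\ .
\end{equation}

\medskip
\noindent{\it $\bullet$ Step 3: the error term.}
The map $y\mapsto\nabla\phi(y)+y/r$ is injective on $D$, and its Jacobian is $\det(S+r^{-1}I)$. Its image lies in the ball of $E$ of radius $2\Lambda+r+1\leq4\Lambda$. Hence $\int_D\det(S+r^{-1}I)\dd y$ is bounded in terms of $n$ and $\Lambda$. Inserting (\ref{step2}) in (\ref{step1}), and using $\det H\geq0$ to extend the integral to all of $E$, we get (\ref{proj0}).
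\end{proof}

\subsection{Proof of Theorem \ref{thm:field}}

Extend $\rho$ by zero outside $B$. The extension is upper semicontinuous, so the functions $\rho^{(\delta)}(x):=\max_{|\xi|\leq\delta}\rho(x+\xi)$ decrease to $\rho$ as $\delta\downarrow0$. Choose $\lambda>1$ and $\delta\in(0,1)$ such that $\lambda^n\int\rho^{(2\delta)}<1$. Mollifying $\lambda^n\rho^{(2\delta)}$ at scale $\delta$, we obtain a non-negative $\rho_1\in C_c^\infty(\R^n)$ with
$$\int\rho_1<1\ ,\qquad\rho_1(x-\xi)\geq\lambda^n\rho(x)\quad\text{for all }x\in B,\ |\xi|\leq\delta\ .$$
Fix a smooth probability density $\chi$ supported in $\{|\xi|\leq\delta/2\}$, and let $\Lambda$ be given by Lemma \ref{lm:average}. All these choices are made before that of $\varepsilon$.

For small $\varepsilon>0$, let $\beta_\varepsilon$ be a smooth probability density on $\R^n$ supported in $\{|y|\leq\varepsilon\}$. By Proposition \ref{prop:lift}(i), there is a normalized $U\in\LL$ with
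$$\det\HH[U](x+iy)\geq\frac1{n!}\,\rho_1(x)\beta_\varepsilon(y)\ .$$
Set $\bar U:=U*\chi*\chi$, which is in $\LL$ by Proposition \ref{prop:lift}(iii). The function $\det^{1/n}$ is concave on positive Hermitian matrices, and $\chi*\chi$ is a probability density supported in $\{|\xi|\leq\delta\}$. So Jensen's inequality gives
$$\det\HH[\bar U](x+iy)\geq\frac{\lambda^n}{n!}\,\rho(x)\beta_\varepsilon(y)\qquad\text{for }x\in B\ .$$
Define $Z_0$ by (\ref{Z0}). Then (\ref{vol0}) shows that
$$|Z_0(x)|\geq\lambda^n\rho(x)/n!\ .$$
Next, integrate (\ref{proj0}) over $B\cap(b+E)$ and use (\ref{mass}). This gives
$$\int_{B\cap(b+E)}|P_EZ_0(x)|\dd x\leq\frac1{k!}+C\sqrt\varepsilon\ ,$$
where $C$ depends only on $n$, $R$ and $\Lambda$. Take $\varepsilon$ so small that the right side is at most $\lambda/k!$ for every $k\leq n-1$. The bodies $Z(x):=\lambda^{-1}Z_0(x)$ then satisfy (\ref{vol}) and (\ref{proj}). \qed

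\section{Application to the multilinear Kakeya inequalities}\label{sect:kakeya}

\subsection{The general inequality: proof of (\ref{main})}

We first check that $W$ is well defined. If $\|g\|<\infty$, the function $\int_\Omega g_\tau(x)\dd\mu(\tau)$ is locally integrable, so for almost every $x$ the quantity $A_g(x,K)$ is finite for all $K$. It is also monotone, homogeneous and translation invariant in $K$. The infimum in (\ref{W}) may therefore be restricted to polytopes with rational vertices, and $W$ is measurable.

Put
$$M:=n!\prod_{j=1}^m\Big(\frac{\|g_j\|}{k_j!}\Big)^{p_j}\ .$$
Let $\rho\geq0$ be continuous, with support in a closed ball $B$ and with $\int\rho<1$. Let $Z$ be given by Theorem \ref{thm:field}, and write $A_j(x):=A_{g_j}(x,Z(x))$. For any $k$-family $g$, Fubini's theorem and (\ref{proj}) give
$$\int_BA_g(x,Z(x))\dd x=\int_\Omega\int_{E_\tau^\perp}g_\tau(b)\Big(\int_{B\cap(b+E_\tau)}|P_{E_\tau}Z(x)|\dd x\Big)\dd b\dd\mu(\tau)\leq\frac{\|g\|}{k!}\ .$$
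On the other hand, taking $K=Z(x)$ in (\ref{W}) and using (\ref{vol}), we have $\rho W\leq n!\prod_jA_j^{p_j}$ almost everywhere on $B$. Since $\sum_jp_j/s=1$, H\"older's inequality yields
\begin{equation}\label{dual}
\int_{\R^n}(\rho W)^{1/s}\dd x\leq(n!)^{1/s}\prod_{j=1}^m\Big(\int_BA_j\dd x\Big)^{p_j/s}\leq M^{1/s}\ .
\end{equation}
By approximation and Fatou's lemma, the bound $\int(\rho W)^{1/s}\leq M^{1/s}$ holds for every measurable $\rho\geq0$ with $\int\rho\leq1$.

Let $w$ be a bounded, compactly supported function with $0\leq w\leq W^{1/(s-1)}$ and $\int w>0$. The choice $\rho=w/\int w$ gives $(\int w)^{1-1/s}\leq M^{1/s}$, that is, $\int w\leq M^{1/(s-1)}$. Taking the supremum over $w$ proves (\ref{main}). \qed

\subsection{Cases of equality: end of the proof of Theorem \ref{thm:main}}

Let ${\rm d}\theta$ be the uniform probability measure on $S^{n-1}$, and let $f(\theta,t)$ be any bounded Borel probability density on $S^{n-1}\times\R$. We regard $f$ as the law of a random hyperplane $\{\theta\cdot x=t\}$. For $1\leq k\leq n-1$, define a $k$-family $g$ on $\Omega=(S^{n-1})^{n-k}$, with the product measure, by
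\begin{equation}\label{crofton}
E_\tau:=\bigcap_{l=1}^{n-k}\theta_l^\perp\ ,\qquad g_\tau(x):=|\theta_1\wedge\dots\wedge\theta_{n-k}|\prod_{l=1}^{n-k}f(\theta_l,\theta_l\cdot x)\ .
\end{equation}
Here $\tau=(\theta_1,\dots,\theta_{n-k})$, and the null set of linearly dependent tuples is discarded. The change of variables $t_l=\theta_l\cdot x$ on $E_\tau^\perp$ shows that $\|g\|=1$.

Let $Z_f(x)$ be the zonoid $\int[0,\theta]\,f(\theta,\theta\cdot x)\dd\theta$, the integral being a Minkowski integral of segments. We need two classical facts about mixed volumes \cite[Chapters 5 and 7]{Sch}. The first is the formula
$$V\big(K[k],[0,\theta_1],\dots,[0,\theta_{n-k}]\big)=\frac{k!}{n!}\,|\theta_1\wedge\dots\wedge\theta_{n-k}|\,|P_{E_\tau}K|\ .$$
The second is the inequality $V(K[k],Z[n-k])^n\geq|K|^k|Z|^{n-k}$. By multilinearity, they give
$$A_g(x,K)=\frac{n!}{k!}\,V\big(K[k],Z_f(x)[n-k]\big)\geq\frac{n!}{k!}\,|K|^{k/n}|Z_f(x)|^{1-k/n}\ .$$
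The first formula with $k=0$, followed by the same change of variables, gives
$$\int_{\R^n}|Z_f(x)|\dd x=\frac1{n!}\int\!\!\int_{\R^n}|\theta_1\wedge\dots\wedge\theta_n|\prod_{l=1}^nf(\theta_l,\theta_l\cdot x)\dd x\dd\theta_1\cdots{\rm d}\theta_n=\frac1{n!}\ .$$

Now let $g_j$ be the family (\ref{crofton}) with $k=k_j$, using the same $f$ for every $j$. Since $\sum_jp_jk_j=n$, we get
$$W(x)\geq(n!)^s\prod_j(k_j!)^{-p_j}\,|Z_f(x)|^{s-1}\ ,$$
and hence
$$\int_{\R^n}W^{\frac1{s-1}}\dd x\geq\Big(n!\prod_j(k_j!)^{-p_j}\Big)^{\frac1{s-1}}\ .$$
So equality holds in (\ref{main}). \qed

\medskip
It follows that the factor $1/n!$ in (\ref{vol}) cannot be replaced by a larger one, since that would improve (\ref{main}).

\subsection{Tubes: proofs of Theorems \ref{thm:guth} and \ref{thm:joints}}

\noindent{\it $\bullet$ Step 1: the upper bounds.}
Take $m=n$ and $k_j=p_j=1$ in Theorem \ref{thm:main}. By (\ref{wedge}), $C_n\leq(n!)^{1/(n-1)}$.

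For Theorem \ref{thm:joints}, take $m=1$, $k_1=1$ and $p_1=n$. Let $h_K$ be the support function of $K$. If the directions of the tubes with $g_T(x)>0$ span $\R^n$, Minkowski's inequality gives
\begin{align*}
A_g(x,K)&=\sum_Tg_T(x)\big(h_K(\omega_T)+h_K(-\omega_T)\big)\\
&=nV\big(Y(x)[n-1],K\big)\geq n|Y(x)|^{\frac{n-1}n}|K|^{\frac1n}\ ,
\end{align*}
with equality for $K=Y(x)$. Thus $W=n^n|Y|^{n-1}$ at $x$. If these directions lie in a hyperplane, thin cylinders orthogonal to it show that $W(x)=0$, and the identity holds again. Therefore (\ref{main}) reads
$$\int_{\R^n}|Y(x)|\dd x\leq\gamma_n\|\T\|^{\frac n{n-1}}\ .$$
Finally, for distinct $T_1,\dots,T_n\in\T$, the arithmetic-geometric mean inequality and (\ref{box}) give
$$A_g(x,K)^n\geq n^n\prod_{j=1}^ng_{T_j}(x)\,|P_{\R\omega_{T_j}}K|\geq n^n|K|\,|\omega_{T_1}\wedge\dots\wedge\omega_{T_n}|\prod_{j=1}^ng_{T_j}(x)\ .$$
Hence $W\geq n^nJ^{n-1}$, which means that $J\leq|Y|$.

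\medskip
\noindent{\it $\bullet$ Step 2: the lower bounds.}
We thicken the standard example from the joints problem. Take $N$ hyperplanes $\{\theta_l\cdot x=b_l\}$, with unit normals, such that any $n$ of the normals are independent and no $n+1$ of the hyperplanes meet. Let $\Sigma_l$ be the slab $\{|\theta_l\cdot x-b_l|<t/2\}$. For $S\subset\{1,\dots,N\}$, write $|\theta_S|$ for the norm of $\bigwedge_{l\in S}\theta_l$, and put $Q_S:=\bigcap_{l\in S}\Sigma_l$.

To each $S$ with $n-1$ elements we associate the tube whose direction $\omega_S$ is orthogonal to all $\theta_l$, $l\in S$, and whose function is
$$g_S:=t^{1-n}|\theta_S|\,1_{Q_S}\ .$$
Each of these tubes has mass one, so they form a family $\T$ with $\|\T\|=\binom N{n-1}$.

If $I$ has $n$ elements, $Q_I$ is a parallelepiped of volume $t^n/|\theta_I|$. For small $t$ these parallelepipeds are disjoint. Up to sign, the vectors $|\theta_S|\omega_S$, for the $n$ subsets $S\subset I$ with $n-1$ elements, are the columns of the cofactor matrix of $(\theta_l)_{l\in I}$. Their determinant thus has absolute value $|\theta_I|^{n-1}$. Consequently, on $Q_I$,
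$$\Big|\bigwedge_{S\subset I}\omega_S\Big|\prod_{S\subset I}g_S=t^{-n(n-1)}|\theta_I|^{n-1}=|Q_I|^{-(n-1)}\ .$$
So each $Q_I$ contributes at least $1$ to $\int J$, and
$$\frac{\int J}{\|\T\|^{n/(n-1)}}\geq\binom Nn\binom N{n-1}^{-\frac n{n-1}}\longrightarrow\gamma_n\qquad\text{as }N\to\infty\ .$$
This completes the proof of Theorem \ref{thm:joints}.

Now use $\T_1=\dots=\T_n=\T$ in (\ref{guth}). On $Q_I$, the $n$ tubes above occur in $n!$ different orders. Letting $N\to\infty$, we get $C_n\geq(n!)^{1/(n-1)}\gamma_n$. The last assertion of Theorem \ref{thm:guth} follows from $n^ne^{1-n}\leq n!\leq n^{n-1}$. \qed

\begin{remark}
For $n=3$, take $N=4$ in Step 2, and let $\T_1,\T_2,\T_3$ be the three pairs of opposite edges of the resulting tetrahedron, as in the discrete setting of \cite{YZ}. The left side of (\ref{guth}) is at least $4$, and each family has mass $2$. Hence $\sqrt2\leq C_3\leq\sqrt6$.
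\end{remark}

\begin{remark}
The constant in (\ref{main}) can be checked against a known sharp inequality. Let $\kappa_k$ be the volume of the unit ball of $\R^k$, and let $\mu$ be the invariant probability measure on the Grassmannian of $k$-dimensional subspaces. Milman and Yehudayoff \cite{MY} proved that
$$\int|P_EK|^{-n}\dd\mu(E)\leq\kappa_n^k\kappa_k^{-n}|K|^{-k}\ .$$
For a $k$-family $g$ indexed by the Grassmannian, H\"older's inequality then gives
$$A_g(x,K)\geq\kappa_k\kappa_n^{-k/n}|K|^{k/n}\Big(\int g_E(x)^{\frac n{n+1}}\dd\mu(E)\Big)^{\frac{n+1}n}\ .$$
Insert this in (\ref{main}), with $m=1$ and $p_1=n/k$. By duality, the $k$-plane transform maps $L^{(n+1)/(k+1)}$ to $L^{n+1}$ with norm at most
$$\bigg(\frac{(n!\,\kappa_n)^k}{(k!\,\kappa_k)^n}\bigg)^{\frac1{n+1}}=\bigg(2^{k-n}\frac{|S^k|^n}{|S^n|^k}\bigg)^{\frac1{n+1}}\ .$$
This is exactly the optimal value found by Christ \cite{Ch} for $k=n-1$, and by Drouot \cite{Dr} for all $k$.
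\end{remark}

\end{document}
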